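\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand\bbC{\mathbb C}
\newcommand\bbP{\mathbb P}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbR{\mathbb R}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cZ{\mathcal Z}
\newcommand\bM{\overline{\mathcal M}}
\newcommand\bP{\overline P}
\newcommand\pa{\partial}
\newcommand\db{\overline\partial}
\newcommand\ddb{i\partial\overline\partial}
\newcommand\WP{\mathrm{WP}}
\newcommand\osc{\operatorname{osc}}
\newcommand\tr{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}
\title[Compactness of asymptotically cylindrical Calabi-Yau moduli]{Compactness of the moduli space of asymptotically cylindrical Calabi-Yau manifolds}
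\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the global structure of the moduli space of polarized asymptotically cylindrical Calabi-Yau manifolds of dimension $n\ge3$ with a fixed cross-section $\mathbb S^1\times S$. Its Weil-Petersson metric has nonnegative bisectional curvature and finite diameter. The metric completion is a normal projective variety, whose new points correspond to varieties with canonical singularities and the same cylindrical end. The Weil-Petersson form is the curvature of an ample line bundle, with the renormalized volume as a continuous potential. We also prove estimates for the Ricci-flat metrics which are uniform over the whole moduli space. In particular, these metrics can neither collapse nor develop a long neck.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

An asymptotically cylindrical Calabi-Yau manifold is a complete Ricci-flat K\"ahler manifold whose end converges exponentially to a cylinder. The construction of these spaces goes back to Tian and Yau \cite{TY} and was completed by Haskins, Hein and Nordstr\"om \cite{HHN}. In dimension three they are the pieces from which twisted connected sum $G_2$-manifolds are assembled \cite{CHNP}. Conlon, Mazzeo and Rochon \cite{CMR} proved that their deformations are unobstructed, and equipped the space of deformations fixing the complex structure at infinity with a Weil-Petersson metric. That theory is local. Here we describe the ends of this moduli space and the behavior of the Ricci-flat metrics there.

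A \textbf{block} is a simply connected projective manifold $Z$ of dimension $n\ge3$ with $H^p(Z;\cO_Z)=0$ for $p>0$, together with a smooth connected divisor $S\in|-K_Z|$ with trivial normal bundle. Then $S$ is the fibre over $\infty$ of a map $f:Z\to\bbP^1$. A \textbf{coordinate} is the pullback $t$ of an affine coordinate on $\bbP^1\setminus\{\infty\}$, and we write $\tau=\log|t|^2$. A \textbf{polarization} is an $f$-ample line bundle $L$. By \cite{HHN}, once the length of the circle is fixed, the class of $L$ on $M=Z\setminus S$ contains a unique Calabi-Yau metric asymptotic to $\bbR\times\mathbb S^1\times S$. Conversely, they show that every simply connected irreducible asymptotically cylindrical Calabi-Yau manifold of dimension $n\ge 3$ is compactified by a block, unless its cross-section is a twisted quotient $(\mathbb S^1\times S)/\mathbb Z_m$. We do not treat the twisted case.

Fix a polarized manifold $(S,L_S)$. Consider polarized blocks whose divisor is identified with $S$ so that $L|_S\cong L_S$, up to isomorphisms which are the identity on $S$. Let $\cM$ be a connected component of their moduli space. Locally this is the relative moduli space of \cite[\S9]{CMR}. The coordinates modulo additive constants are the nonzero vectors of an orbifold line bundle $\cT$ on $\cM$. With the volume form $\mu$ normalized as in \S\ref{wp}, the negative of the renormalized volume is
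$$
\psi(Z,t)=\lim_{T\to\infty}\big(T-\mu(\{\tau\le T\})\big),
$$
and $e^\psi$ is a Hermitian metric on $\cT$.

\begin{Theorem}\label{A}
After multiplication by a constant, the Weil-Petersson form is $\omega_\WP=\ddb\psi$. It has nonnegative holomorphic bisectional curvature.
\end{Theorem}

In a \textbf{singular block} we only require that $Z$ be a normal projective variety with Gorenstein canonical singularities, smooth near $S$, and that $S\in|-K_Z|$ be a fibre of a map $f:Z\to\bbP^1$. Its polarization is an $f$-ample $\bbQ$-Cartier class. Our main result is the following.

\begin{Theorem}\label{B}
The space $\cM$ is Zariski open in a normal projective variety $\bM$ whose points are represented by singular blocks with the same divisor $(S,L_S)$. The metric completion of $(\cM,\omega_\WP)$ is homeomorphic to $\bM$. The bundle $\cT^{-1}$ extends to an ample $\bbQ$-line bundle on $\bM$, with continuous metric. In particular $\cM$ has finite diameter, and its volume is $(2\pi)^dc_1(\cT^{-1})^d/d!$, where $d=\dim\cM$.
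\end{Theorem}

For example, let $S=\{F_0=0\}$ be a quartic surface and let $Z$ be the blow-up of $\bbP^3$ along a curve $\{F_0=F_1=0\}$. Then $\bM=|\cO_S(4)|=\bbP^{33}$, and $\psi$ is the average of $\log|F_1|^2$ over $S$, up to a constant.

The compactness of $\bM$ carries over to the Ricci-flat metrics. Let $g_\infty$ be the metric of the fixed cylinder.

\begin{Theorem}\label{C}
There are constants $T,\delta>0$ and $C_k$ with the following property. Each point of $\cM$ admits a coordinate, and an identification of $\{\tau\ge T\}$ with a half-cylinder, for which its Calabi-Yau metric $g$ satisfies
$$
\operatorname{diam}_g\{\tau\le T\}\le C_0,\qquad |\nabla^k(g-g_\infty)|\le C_ke^{-\delta\tau}\ \text{ on }\{\tau\ge T\}.
$$
If a sequence in $\cM$ converges to $b\in\bM$, the metrics converge smoothly on compact subsets of the regular locus of $Z_b\setminus S$. The limit is a Ricci-flat K\"ahler metric with locally bounded potentials, asymptotic to $g_\infty$.
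\end{Theorem}

The algebraic part of the argument allows $S$ to move. The matching constructions of \cite{CHNP} use the fact that a generic K3 surface with suitable Picard lattice occurs in a given family of blocks. If singularities are allowed, every such surface occurs.

\begin{Corollary}\label{D}
Let $(Z,S,L)$ be a polarized block of dimension three. Take a smooth polarized family of K3 surfaces over an irreducible variety, containing $(S,L|_S)$, along which the image of $\operatorname{Pic}Z$ remains algebraic. Then every member is the divisor of a possibly singular block which is a limit of deformations of $Z$.
\end{Corollary}

In dimension two the analogous picture is classical. Rational elliptic surfaces with a given smooth fibre $E$ are parametrized by a finite quotient of the torus $E\otimes E_8$ \cite{Lo}; see \cite{He,CC} for the metrics. This rests on a global Torelli theorem, which is not available in higher dimensions. Fano threefolds containing a fixed K3 surface were studied in \cite{Be,Ma}. They carry an integrable system, and the sign of the curvature on the base of such a system was observed by Lu \cite{Lu}. Noncompact moduli spaces of Calabi-Yau fibrations over curves are constructed in \cite{HH}.

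For compact Calabi-Yau manifolds, a degeneration lies at finite Weil-Petersson distance exactly when it has a model with canonical central fibre \cite{Wa,To,Ta}, and the metrics then converge \cite{RZ}. Many degenerations have no such model. The main new point here is that, when the cross-section is fixed, \emph{every} degeneration has one. Its proof uses dual complexes in the spirit of \cite{KX}. We also borrow the estimate of distances by Dirichlet energy from \cite{Li}, the use of $L^2$ estimates to lift deformations from \cite{Ber}, and the comparison with an auxiliary Monge-Amp\`ere equation from \cite{GPT}.

We prove Theorem~\ref{A} in \S\ref{wp}. Degenerations are studied in \S\ref{deg}, where Corollary~\ref{D} is deduced, and $\bM$ is constructed in \S\ref{mod}. After showing in \S\ref{vol} that $\psi$ is continuous, we prove Theorem~\ref{B} in \S\ref{com} and Theorem~\ref{C} in \S\ref{met}.

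\section{The Weil-Petersson metric and the renormalized volume}\label{wp}

Fix a holomorphic volume form $\sigma$ on $S$ with $2\pi\int_Si^{(n-1)^2}\sigma\wedge\overline\sigma=1$. On a block, possibly singular, let $\Omega$ be the $n$-form with a simple pole along $S$ and residue $\sigma$, and put $\mu=i^{n^2}\Omega\wedge\overline\Omega$. Up to a relative error $O(e^{-\tau/2})$, the measure $\mu$ is a product on the end, of mass one per unit of $\tau$. Hence $\psi$ is well defined and
$$
\psi(Z,\lambda t+a)=\psi(Z,t)+\log|\lambda|^2 .
$$

Let $Z$ be a smooth block. The sequence $0\to K_Z\to\cO_Z\to\cO_S\to0$ gives $H^p(S;\cO_S)=0$ for $0<p<n-1$. In particular $S$ has no holomorphic vector fields. Deformations of the pair $(Z,S)$ are unobstructed \cite[\S6]{CMR}, and $L$ extends uniquely to them. The differential of the forgetful map to the Kuranishi space of $S$ has kernel
$$
H^1(Z;T_Z(-S))\cong H^1(Z;\Omega_Z^{n-1}),
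$$
the isomorphism being contraction with $\Omega$. This kernel has constant dimension, so $\cM$ is an orbifold and we obtain an isomorphism
$$
\kappa:T\cM\longrightarrow H^{n-1,1}(Z).
$$
Since $H^{n,2}(Z)=0$, all of $H^{n-1,1}(Z)$ is primitive, for every K\"ahler class.

The class $[\Omega]\in H^n(M;\bbC)$ has constant residue. Its Gauss-Manin derivative $\nabla_\xi[\Omega]$ therefore comes from $H^n(Z;\bbC)$, and it lies in $F^{n-1}$ by transversality. As $H^{n,0}(Z)=H^{n-2,0}(S)=0$, it is the restriction of a unique class of type $(n-1,1)$, which is $\kappa(\xi)$ by Griffiths' formula. Thus $\kappa$ is holomorphic.

\begin{lemma}\label{hodge}
Up to a constant factor, which we normalize to be $1$,
$$
|\xi|^2_\WP=-i^{n^2}\int_Z\kappa(\xi)\wedge\overline{\kappa(\xi)}.
$$
\end{lemma}
\begin{proof}
By definition, $|\xi|_\WP$ is the $L^2$-norm of the $L^2$-harmonic Beltrami form $\varphi$ on $M$ representing $\xi$. The form $\alpha=\iota_\varphi\Omega$ is harmonic and decays exponentially \cite[\S\S3, 6]{CMR}. In the family of complex structures on $M$ constructed there, the derivative of $\Omega$ is $\alpha+u\Omega$ with $u$ decaying. Both this form and $\alpha$ are closed, so $u$ is holomorphic and vanishes. Hence $\alpha$ represents $\nabla_\xi[\Omega]$.

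There are no $L^2$-harmonic forms of type $(0,n-2)$ \cite[\S3]{CMR}, and so none of type $(n,2)$. Hence $\alpha$ is primitive, and $\|\varphi\|^2_{L^2}$ is a multiple of $-i^{n^2}\int_M\alpha\wedge\overline\alpha$. The factor is determined by the constant $|\Omega|_g$, which can be read off at infinity and is the same at all points of $\cM$. Finally, the intersection pairing of two compactly supported classes depends only on their images in $H^n(M;\bbC)$, and it agrees with the pairing on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{hodge}, $\kappa$ is a holomorphic isometry onto the top Hodge bundle of the polarized variation $H^n_{\rm prim}(Z)$. If $\vartheta$ denotes the Higgs field, Griffiths' curvature formula \cite{Gr} gives
$$
R(\xi,\overline\xi,\eta,\overline\eta)=\|\vartheta_\xi\kappa(\eta)\|^2\ge0 .
$$

Now take a family $\cZ\to B$ over a polydisc, with a coordinate $t$ depending holomorphically on $b\in B$. Choose a smooth trivialization of the family which is the identity on $S$ and preserves $t$ near $S$. The forms $\Omega_b$ then become closed forms on a fixed manifold $M$, and $\Omega_b-\Omega_0=O(e^{-\tau/2})$ in the cylindrical metric. This difference defines a class $\gamma(b)\in H^n_c(M;\bbC)$.

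We claim that $\gamma$ is holomorphic. Let $W$ be the $(1,0)$-part of the lift of $\pa/\pa\overline b_j$ given by the trivialization. It is vertical, vanishes along $S$, and annihilates $t$ near $S$. Since $\Omega$ is a holomorphic relative form, Cartan's formula gives $\pa\Omega_b/\pa\overline b_j=d(\iota_W\Omega_b)$. As $\iota_W\Omega_b=O(e^{-\tau/2})$, the claim follows.

For large $T$, the set $\{\tau\le T\}$ does not depend on $b$. Therefore
$$
\psi(b)-\psi(0)=-\int_M(\mu_b-\mu_0)=-i^{n^2}\int_M\big(\gamma\wedge\overline\gamma+\gamma\wedge\overline\Omega_0+\Omega_0\wedge\overline\gamma\big).
$$
The last two terms are pluriharmonic in $b$, and $\pa_\xi\gamma$ maps to $\nabla_\xi[\Omega]$. Lemma~\ref{hodge} now gives $\ddb\psi=\omega_\WP$.
\end{proof}

In \cite[\S9]{CMR}, the Weil-Petersson class is attached to the bundle of logarithmic volume forms. On $\cM$ that bundle is trivialized by the residue, and we make no use of that description.

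\section{Degenerations with smooth limiting cross-section}\label{deg}

We use the terminology of \cite{KM,Ko}, adjunction and its inversion, and the following results.
\begin{itemize}
\item[(a)] Let $(X,\Delta)$ be $\bbQ$-factorial, dlt and projective over a curve. Suppose that $K_X+\Delta$ is relatively $\bbQ$-linearly equivalent to an effective divisor $E$ supported on part, but not all, of one fibre. Then the relative minimal model program with scaling terminates and contracts exactly the components of $E$ \cite[Theorem~1.8]{Bi1}.
\item[(b)] Let $(X,\Delta)$ be dlt and projective over a base, with connected fibres and $K_X+\Delta$ relatively trivial. Then the minimal lc centres meeting a given fibre have the same dimension. If the base is a point, $\lfloor\Delta\rfloor$ has at most two connected components \cite[4.37, 4.40]{Ko}.
\end{itemize}

\begin{theorem}\label{ext}
Let $C$ be a smooth curve and $0\in C$. Consider a projective family of polarized blocks over $C\setminus\{0\}$ whose divisors extend to a smooth polarized family $\cS^+\to C$ with trivial relative canonical bundle. After a finite base change and shrinking $C$, it extends to a flat family of singular blocks with divisor $\cS^+$ and $\bbQ$-Cartier polarization. Such an extension is unique.
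\end{theorem}
\begin{proof}
Let $s$ be a local parameter at $0$. On each model $\cZ$ we write $\cS$ for the horizontal divisor and $Z_0$ for the central fibre. By semistable reduction and (a), we may start with a $\bbQ$-factorial dlt model $(\cZ,\cS+Z_0)$ with $Z_0$ reduced and $K_\cZ+\cS\sim0$.

\emph{Step 1: the components form a chain.} Adjunction gives a dlt pair on $\cS$. This pair and $(\cS^+,S)$, where $S$ is the central fibre of $\cS^+$, both have trivial log canonical class and an lc place over $0$. They are therefore crepant birational. Since $(\cS^+,S)$ has only one lc place, $\cS\cap Z_0$ is irreducible, and it is a minimal lc centre.

By (b), all minimal lc centres have codimension two, and each component of $Z_0$ contains at most two of them. So the dual complex of $\cS+Z_0$ is a connected graph of valency at most two, in which $\cS$ has valency one. It is a chain $\cS,Y_0,\dots,Y_r$. The pair induced on the last component $Y_r$ is plt, with a single lc place.

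\emph{Step 2: we keep only the last component.} Apply (a) to $\cS+\epsilon(Y_0+\dots+Y_{r-1})$. We obtain a $\bbQ$-factorial crepant model, again denoted by $\cZ$, whose central fibre $Z_0$ is birational to $Y_r$.

Let $\Theta$ be the different of $\cS$ on the normalization $Z_0^\nu$. It is a reduced divisor, because $K_\cZ+\cS+Z_0$ is Cartier and the pair is lc. It is nonzero, because $\cS$ is $\bbQ$-Cartier and meets $Z_0$. The pair $(Z_0^\nu,\Theta)$ is crepant birational to the plt pair on $Y_r$, so it is plt and $\Theta$ is irreducible. Removing $\cS$ from the boundary lowers the coefficient of $\Theta$. By inversion of adjunction, $(\cZ,Z_0)$ is plt and $Z_0$ is normal. Since $Z_0$ is also Cartier, $\cZ$ is smooth at the generic point of $\Theta$, and $\cS|_{Z_0}=\Theta$. The argument of this paragraph used only that $\cS$ is $\bbQ$-Cartier, rather than $\bbQ$-factoriality.

\emph{Step 3: the pencil extends.} The direct image of $\cO(\cS)$ on $C$ is free of rank two. Choose a basis $e_0,e_1$, with divisors $\cS$ and $\cS'$. The restrictions of $e_0,e_1$ to $Z_0$ are linearly independent, since a section vanishing on $Z_0$ is divisible by $s$.

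The divisors $\cS$ and $\cS'$ are $\bbQ$-Cartier and disjoint away from $Z_0$. If they met, their intersection would have codimension two and so would equal $\Theta$. Then $\cS'|_{Z_0}$ would contain $\Theta$ and be linearly equivalent to it, contradicting independence. So they are disjoint, $\cS$ is Cartier, and we get a map $f:\cZ\to\bbP^1\times C$.

\emph{Step 4: the polarization.} The variety $\cZ$ is klt, $K_\cZ$ is $f$-trivial, and the closure of $L$ is $f$-big. By \cite{BCHM}, $L$ has an ample model over $\bbP^1\times C$. We replace $\cZ$ by it. This modification is small, since it changes nothing away from the irreducible fibre $Z_0$. The divisor $\cS$ is still Cartier, so the conclusions of Step 2 persist. Thus $Z_0$ is klt with Cartier canonical class, and hence Gorenstein and canonical.

The Cartier divisor $\Theta\subset\cS$ is normal and klt, so $(\cS,\Theta)$ is plt. It is crepant birational to $(\cS^+,S)$, so $\cS\dashrightarrow\cS^+$ is an isomorphism in codimension one. This map preserves a relatively ample class and is therefore an isomorphism. As $\cS$ and $S$ are smooth Cartier divisors in $\cZ$ and $Z_0$, both are smooth along them. This proves existence.

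\emph{Step 5: uniqueness.} Let $\cZ$ and $\cZ'$ be two extensions, with coordinates $t$ and $t'$. The pairs $(\cZ,\cS+Z_0)$ and $(\cZ',\cS'+Z_0')$ are crepant birational, since the same form $\Omega\wedge ds/s$ trivializes both log canonical classes. The first has normal crossings near $\cS$ and is plt elsewhere. Its lc places over $0$, normalized by $v(s)=1$, are thus the monomial valuations $v_a$ along $S$ with $v_a(t)=-a$, for rational $a\ge0$. Here $v_0=\operatorname{ord}_{Z_0}$.

The same holds for $\cZ'$, so $v_a=v'_{a'}$ for a bijection $a\mapsto a'$. We have $t'=\lambda t+\beta$ with $\lambda,\beta\in\bbC(C)$, so $a'=-v_a(t')$ is nondecreasing in $a$. Hence $v_0=v_0'$. The birational map $\cZ\dashrightarrow\cZ'$ is then an isomorphism in codimension one. It preserves the class $L+k\cS$, which is relatively ample for large $k$, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
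Consider the sequence $0\to T_Z(-S)\to T_Z(-\log S)\to T_S\to0$. Its connecting map on $H^1(S;T_S)$ is dual to the restriction $H^{1,1}(Z)\to H^{1,1}(S)$ \cite{Be}. Since $(Z,S)$ is unobstructed, its deformations submerse onto those deformations of $S$ which preserve the image of $\operatorname{Pic}Z$.

So the members of the family which are divisors of deformations of $Z$ fill an analytic open set of the base. Those deformations lie in countably many algebraic families, one of which must dominate the base. Choose a curve through the given member meeting the image of this family. Lift it after a finite base change and apply Theorem~\ref{ext}.
\end{proof}

\section{The compactified moduli space}\label{mod}

\begin{lemma}\label{bdd}
There are integers $k,m$, depending only on $(S,L_S)$ and $L^n$, such that $\cL=m(L+kS)$ is Cartier and very ample on every singular block polarized by a $\bbQ$-Cartier Weil divisor $L$ with these invariants.
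\end{lemma}
\begin{proof}
Choose $k_1$ with $L^n+nk_1L_S^{n-1}>0$. For large $a$, write $L+k_1S$ as the difference of the nef classes $L+aS$ and $(a-k_1)S$. Siu's inequality shows that it is big. So there is an effective $\bbQ$-divisor $\Delta\sim_\bbQ L+jS$, with $j\le k_1$, which does not contain $S$.

Fix a rational $c>0$ such that $(S,c\Delta_S)$ is klt for every effective $\Delta_S\sim_\bbQ L_S$. By inversion of adjunction, the non-lc locus of $(Z,c\Delta)$ misses $S$. It therefore lies in fibres of $f$, on which $K_Z+c\Delta$ is ample. By the cone theorem \cite[Theorem~1.1]{Fu}, every $(K_Z+c\Delta)$-negative extremal ray is then spanned by a curve $\Gamma$ with $(K_Z+c\Delta)\cdot\Gamma\ge-2n$. Such a curve is not in a fibre, so $S\cdot\Gamma\ge1$. Thus $K_Z+c\Delta+2nS$ is nef, and $L+kS$ is ample for any fixed $k>k_1+2n/c$.

If $S',S''$ are general fibres, $(Z,\frac12S'+\frac12S'')$ is a klt Calabi-Yau pair. On such pairs, an ample Weil divisor of fixed volume has a fixed multiple which is Cartier and very ample. This follows from \cite[Theorems~1.1 and 1.7]{Bi2} and the boundedness of stable pairs \cite{HMX}.
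\end{proof}

In the family given by Theorem~\ref{ext}, the sheaf $\cO(m(L+k\cS))$ is Cohen-Macaulay \cite[5.25]{KM}. Its restriction to $Z_0$ is therefore the line bundle $\cL$, and so it is itself invertible. By Kawamata-Viehweg vanishing, $\cL$ and $\cL(-S)$ have no higher cohomology. Sections of $\cL$ thus extend in families, and $H^0(Z;\cL)\to H^0(S;L_S^m)$ is onto.

Put $N+1=h^0(Z;\cL)$ and fix an embedding of $S$ by $|L_S^m|$ into a linear subspace of $\bbP^N$. Let $G\subset\operatorname{PGL}_{N+1}$ be the group fixing this subspace pointwise. In the Hilbert scheme of subschemes containing $S$, the blocks of $\cM$ embedded by $|\cL|$ form a smooth connected open subset $P$, and $\cM=P/G$.

Next consider the open subset of this Hilbert scheme consisting of nondegenerate, linearly normal varieties $Z$ with Gorenstein canonical singularities, smooth along $S$, on which $\cO(1)$ has no higher cohomology. Let $\bP$ be the normalization of the closure of $P$ in it. By semicontinuity, each fibre $Z_b$ of the universal family $\cZ\to\bP$ satisfies $K_{Z_b}+S\sim0$ and $h^0(\cO(S))=2$, with $\cO(S)|_S$ trivial. So $Z_b$ is a singular block, and $\cT$ extends to an equivariant line bundle on $\bP$.

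\begin{proposition}
The quotient $\bM=\bP/G$ is a compact normal algebraic space containing $\cM$ as a dense Zariski open subset. A power of $\cT$ descends to it.
\end{proposition}
\begin{proof}
The valuative criteria may be tested on curves whose generic point lies in $P$. By the uniqueness in Theorem~\ref{ext}, the action of $G$ is proper. Its stabilizers are then proper and affine, hence finite. By \cite{KeM}, the quotient exists as a separated algebraic space, and a power of $\cT$ descends. It is complete by the existence statement in Theorem~\ref{ext}, Lemma~\ref{bdd} and the discussion above.
\end{proof}

We will use the following charts. Let $c:\bP\to\bbP(W)$ assign to $Z_b$ its Chow form. This map is equivariant and has finite fibres. The stabilizer of $c(b_0)$ is finite, so near $c(b_0)$ the $G$-orbits are the fibres of a holomorphic submersion $q$ to some $\bbC^r$. Take a transversal invariant under this stabilizer, and let $U$ be a small neighborhood of $b_0$ in its preimage. We call $U$ a \textbf{slice}. It is normal, a finite quotient of it is a neighborhood in $\bM$, and $y=q\circ c$ has finite fibres on $U$.

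Finally, fix a Hermitian metric on $\cO_{\bbP^N}(1)$ whose curvature $\theta$ is K\"ahler and restricts to the Ricci-flat metric of $S$. This is possible because K\"ahler metrics extend from submanifolds within a given K\"ahler class \cite{CGZ}.

\section{Continuity of the renormalized volume}\label{vol}

Choose a coordinate $t$ depending holomorphically on $b$ near a point $b_0\in\bP$.

\begin{lemma}\label{int}
There is $\epsilon>0$ such that, for each $T$, the integrals
$$
\int_{Z_b\cap\{\tau\le T\}}(\mu/\theta^n)^\epsilon\,\mu
$$
are uniformly bounded for $b$ near $b_0$.
\end{lemma}
\begin{proof}
Define an ideal $\mathfrak a$ by writing the image of $\Omega^n_{\cZ/\bP}\to\omega_{\cZ/\bP}$ as $\mathfrak a\cdot\omega_{\cZ/\bP}$. On $\{\tau\le T\}$, the ratio $\theta^n/\mu$ is comparable to $|\mathfrak a|^2$. The fibres are canonical and the family is of finite type, so there is $\epsilon>0$ such that $(Z_b,\mathfrak a^\epsilon)$ is klt for all $b$.

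We apply semistable reduction over a base of arbitrary dimension \cite{AK,ALT}. It gives a smooth alteration $B\to\bP$, a normal crossing divisor $\sum B_i$ on $B$, and a smooth modification $\mathcal Y$ of $\cZ_B=\cZ\times_{\bP}B$. On $\mathcal Y$, the ideal $\mathfrak a$ is principal and cosupported in a simple normal crossing divisor. Locally this divisor is a union of coordinate hyperplanes $\{z_j=0\}$, and the equations $s_i$ of the $B_i$ pull back to
$$
s_i=\prod_{j\in J_i}z_j,\qquad\text{with the sets $J_i$ disjoint}.
$$
The remaining coordinates on $B$ pull back to coordinates.

In such a chart our measure is bounded by a constant times $\prod|z_j|^{2a_j}$ times the relative logarithmic volume form. Here $a_j$ is the log discrepancy of $\{z_j=0\}$ for $\cZ_B$, with the ideal $\mathfrak a^\epsilon$ and the pullback of $\sum B_i$ as boundary. By inversion of adjunction, this pair is plt over the generic point of each $B_i$, and klt over the generic point of $B$. So $a_j>0$, except for at most one index in each $J_i$, for which $a_j=0$.

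On a fibre, use the equation above to eliminate one variable from each $J_i$, choosing the exceptional one if it exists. The integral is then bounded by a product of convergent integrals $\int_{|z|<1}|z|^{2a_j-2}\,i\,dz\wedge d\overline z$. Finitely many charts suffice. This proves the bound for general $b$, and Fatou's lemma gives it for all $b$.
\end{proof}

\begin{corollary}\label{cont}
The function $\psi$ is continuous on $\bP$. Moreover, for each $\eta>0$, the singular set of $Z_{b_0}$ has a neighborhood $O$ with $\mu(O\cap Z_b)<\eta$ for all $b$ near $b_0$.
\end{corollary}
\begin{proof}
The $\theta$-volume of $Z_b$ is constant, and the family is smooth along the regular locus of $Z_{b_0}$. So $\theta^n(O\cap Z_b)$ is uniformly small when $O$ is small. The second statement follows from H\"older's inequality and Lemma~\ref{int}. The region outside $O$, which includes the end, contributes continuously to $\psi$.
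\end{proof}

\section{The completion of the Weil-Petersson metric}\label{com}

Let $d_\WP$ be the distance function of $\cM$. We bound it first from above and then from below.

\begin{proposition}\label{up}
The function $d_\WP$ extends to a continuous pseudometric on $\bM$.
\end{proposition}
\begin{proof}
Let $U$ be a slice and $\rho:B\to U$ a resolution for which $\rho^{-1}(U\setminus P)$ is a normal crossing divisor. Near a point of $B$, pass to a branched cover by a polydisc, with boundary $\{u_1\cdots u_k=0\}$, on which the monodromy of $H^n(Z)$ is unipotent. The bundle $F=H^{n-1,1}$ has a canonical extension. A frame $e_a$ of this extension, and its dual frame $e^*_a$, have norms bounded by a power of $\ell=-\log|u_1\cdots u_k|$ \cite{CKS}.

Since $F$ is semipositive, $\log|e_a^*|$ is plurisubharmonic. It grows at most like $\log\ell$, so it is locally bounded above. The coefficients of $\kappa(\pa/\pa u_i)$ in the frame $e_a$ are therefore bounded by $C|\pa/\pa u_i|_\WP$. This last function is locally square integrable, because $\omega_\WP$ has the bounded potential $\psi$. So the coefficients extend holomorphically, and for some $p$,
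$$
\omega_\WP\le C\ell^{\,p}\sum i\,du_j\wedge d\overline u_j .
$$

It follows that the functions $D=d_\WP(x_0,\cdot)$, for $x_0\in\cM$, have gradients bounded in every $L^q$, uniformly in $x_0$. By Morrey's inequality they extend equicontinuously to $B$. So $d_\WP$ extends continuously to $B\times B$. Since the fibres of $\rho$ are connected and projective, it remains to prove that $D$ is constant on each small holomorphic disc $\phi$ contracted by $\rho$.

Translate $\phi$ in a coordinate chart to obtain discs $\phi_j\to\phi$ which are not contained in the boundary. On a smaller disc, the Dirichlet energy of $D\circ\phi_j$ is at most
$$
C\int\phi_j^*\omega_\WP\le C'\osc(\psi\circ\rho\circ\phi_j),
$$
where the oscillation is taken over the whole disc. The right side tends to zero by Corollary~\ref{cont}. Hence the uniform limit $D\circ\phi$ is constant.
\end{proof}

\begin{proposition}\label{low}
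On a sufficiently small slice $U$, we have $|dy(\xi)|\le C|\xi|_\WP$ for all vectors $\xi$ tangent to $U\cap P$.
\end{proposition}
\begin{proof}
Let $Z=Z_b$ be smooth and let $\alpha$ be the $\theta$-harmonic form on $Z$ representing $\kappa(\xi)$. It is primitive, so its $L^2$-norm is a fixed multiple of $|\xi|_\WP$ by Lemma~\ref{hodge}. Write $\alpha=\iota_\varphi\Omega$, where $\varphi$ is a $(0,1)$-form with values in $T_Z(-S)$.

Let $x_0,\dots,x_N\in H^0(Z;\cL)$ be the homogeneous coordinates and $\nabla$ the Chern connection. The $\cL$-valued $(n,1)$-form $\alpha\wedge\nabla x_i$ is $\db$-closed, because $\alpha\wedge\theta=0$. Also $|\nabla x_i|_\theta\le C$ independently of $b$. Since $\cL$ has curvature $\theta$, H\"ormander's theorem solves $\db u_i=\alpha\wedge\nabla x_i$ with $\|u_i\|_{L^2}\le C|\xi|_\WP$. With the appropriate sign, $\dot x_i=\pm u_i/\Omega$ is a smooth section of $\cL(-S)$ satisfying
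$$
\db\dot x_i=\iota_\varphi\nabla x_i,\qquad\int_Z|\dot x_i|^2\mu\le C|\xi|^2_\WP .
$$

By the Euler sequence, $(\dot x_i)$ defines a section $V$ of $T_{\bbP^N}|_Z(-S)$ with $\db V=\varphi$. Its normal component is therefore holomorphic. It is a tangent vector $\widetilde\xi\in T_bP$ with Kodaira-Spencer class $\pm\xi$. On a compact subset of the regular locus of $Z_{b_0}\setminus S$, and for $b$ near $b_0$, interior estimates bound this normal field pointwise by $C|\xi|_\WP$.

Now the Chow form satisfies
$$
\frac{c(Z)(H_0,H_1,\dots,H_n)}{c(Z)(H_0',H_1,\dots,H_n)}=\prod_{p\in Z\cap H_1\cap\dots\cap H_n}\frac{H_0(p)}{H_0'(p)} .
$$
Changing one hyperplane at a time, we can express affine coordinates of $c(Z_b)$ as holomorphic functions of finitely many such intersection points. We choose the hyperplanes generically, so that for $Z_{b_0}$ the intersections are transverse and lie in the regular locus of $Z_{b_0}\setminus S$. Hence $|dc(\widetilde\xi)|\le C|\xi|_\WP$. Finally, $\widetilde\xi$ differs from $\pm\xi$ by a vector tangent to the $G$-orbit, and $q\circ c$ is constant along the orbit.
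\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $x\in\bM$ be represented by $b_0$. Since $y$ has finite fibres, there are arbitrarily small slices $U$ at $b_0$ such that $|y-y(b_0)|$ has a positive lower bound on $\pa U$. By Proposition~\ref{low}, paths in $\cM$ which start close to $x$ and leave the image of $U$ have length bounded below. So the pseudometric of Proposition~\ref{up} is a metric. It is continuous on the compact space $\bM$, and hence induces its topology. As $\cM$ is dense, $\bM$ is the metric completion.

By Corollary~\ref{cont} and Proposition~\ref{low}, for some $c>0$ the function $\psi-c|y|^2$ is continuous on $U$ and plurisubharmonic on $U\cap P$. It is thus plurisubharmonic on the normal space $U$. If $Y\subset\bM$ is an irreducible subvariety of dimension $k>0$, Bedford-Taylor theory gives
$$
(2\pi)^k\,c_1(\cT^{-1})^k\cdot Y=\int_Y(\ddb\psi)^k>0,
$$
where positivity holds because $y$ has finite fibres. By the Nakai-Moishezon criterion for algebraic spaces \cite{Ko2}, $\cT^{-1}$ is ample, and $\bM$ is projective. The case $Y=\bM$ gives the volume, since the measure puts no mass on $\bM\setminus\cM$.
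\end{proof}

\section{Compactness of the Calabi-Yau metrics}\label{met}

Finitely many small compact neighborhoods in $\bP$ map onto $\bM$. We work in one of them, with a holomorphically varying coordinate $t$. All constants below are uniform over the smooth fibres $Z_b$ in this neighborhood. Choose $T_0$ such that $f$ is smooth over $\{\tau\ge T_0-1\}$ for all $b$. Trivialize $f$ smoothly there, continuously in $b$, by a trivialization which is the identity on $S$.

\begin{lemma}\label{har}
Let $O$ be either $\cZ$ or $\cZ\setminus\cS$, and let $b_j\to b$. Let $u_j\le1$ be functions on $O\cap Z_{b_j}$ with $\ddb u_j\ge-C_K\theta$ on each compact set $K\subset O$. Suppose that $u_j(x_j)=0$, with $x_j$ in a fixed compact subset of $O$. Then the $u_j$ are bounded in $L^1$ on compact subsets of the regular locus of $O\cap Z_b$.
\end{lemma}
\begin{proof}
The regular locus is connected. So if the conclusion fails, a subsequence tends to $-\infty$ locally uniformly on it. We may assume that $x_j\to x$. A general linear space of codimension $n-1$ through $x$ cuts $Z_b$ in a curve meeting the singular locus in a finite set. Choose a small sphere around $x$ which avoids this set, and translate the linear space so that it passes through $x_j$. We get curves in $Z_{b_j}$ through $x_j$, on whose boundaries $u_j\to-\infty$. This contradicts the maximum principle for $u_j$ plus a bounded local potential of $C_K\theta$.
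\end{proof}

\begin{lemma}\label{kol}
Given $p>1$ and $A$, there is $C_1$ such that every $\theta$-plurisubharmonic solution of $(\theta+\ddb v)^n=F\theta^n$ on $Z_b$ with $\|F\|_{L^p(\theta^n)}\le A$ satisfies $\osc v\le C_1$.
\end{lemma}
\begin{proof}
By Ko\l odziej's estimate, in the uniform form of \cite[Theorem~A]{DGG}, it suffices to find $\alpha>0$ and $C$ such that $\int e^{-\alpha\phi}\theta^n\le C$ for all $\theta$-plurisubharmonic $\phi$ with $\sup\phi=0$.

There are finitely many linear projections $\pi:Z_b\to\bbP^n$, with centres at a definite distance from $Z_b$, such that $\theta^n\le C\sum\pi^*\omega_{FS}^n$. Let $\pi_*\phi$ be the sum of $\phi$ over the fibres. Up to a bounded function, it is plurisubharmonic with respect to a fixed multiple of $\omega_{FS}$. Its supremum is bounded below by Lemma~\ref{har}. Since $\phi\ge\pi^*\pi_*\phi$, the required inequality follows from Skoda's estimate on $\bbP^n$.
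\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
After a fixed rescaling, the K\"ahler class is that of $\theta|_M$, and the cylinder has K\"ahler form $\omega_\infty=\theta|_S+a\,i\pa\tau\wedge\db\tau$ for some $a>0$. Let $\nu$ be the constant multiple of $\mu$ which is asymptotic to $\omega_\infty^n$.

\emph{Step 1: the reference metric.} Put $\omega_0=\theta+\ddb h(\tau)$, where $h$ is convex, vanishes for $\tau\le T_0$, and satisfies $h'=a\tau+\beta$ for $\tau\ge T_1$. Then $\omega_0^n=(1+O(e^{-\tau/2}))\nu$ on the end, and
$$
\int_{\{\tau\le T\}}\omega_0^n=\int_{\{\tau\le T\}}\theta^n+2\pi n\,h'(T)\int_S\theta^{n-1}.
$$
The condition $\int_M(\omega_0^n-\nu)=0$ thus determines $\beta$ as an affine function of $\psi$. By Corollary~\ref{cont}, $\beta$ is bounded. So we can fix $T_1$ and let $h$ depend continuously on $b$.

By \cite[Theorem~4.1]{HHN}, the Calabi-Yau metric is $\omega=\omega_0+\ddb u$, where $\omega^n=\nu$ and $u$ converges exponentially to a constant.

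\emph{Step 2: an upper bound for $u$.} Let $\chi=e^{-\tau/4}$. Fix $T\ge\max(T_1,0)$ so large that on $\{\tau\ge T\}$,
\begin{equation}\label{bar}
(\omega_0+\ddb\chi)^n>\nu,\qquad\tr_{\omega_0}\ddb(u+\chi)>0 .
\end{equation}
The second inequality is possible because the inequality of arithmetic and geometric means gives $\tr_{\omega_0}\ddb u\ge-Ce^{-\tau/2}$. Normalize $u$ by $\max_{\{\tau\le T\}}u=0$. Since $\tau$ is pluriharmonic, the maximum principle applied to $u+\chi-\eta\tau$, with $\eta\to0$, gives $u\le1$ on $M$.

Lemma~\ref{har} and Corollary~\ref{cont} now show that for each $T'$,
\begin{equation}\label{small}
\nu(\{u\le-s\}\cap\{\tau\le T'+1\})\longrightarrow0\quad\text{as }s\to\infty,
\end{equation}
uniformly in $b$.

\emph{Step 3: a lower bound for $u$.} Take $\epsilon$ from Lemma~\ref{int}. Let $C_1$ be the constant of Lemma~\ref{kol} for $p=1+\epsilon/2$ and $A=2\|1\|_{L^p}$. Choose a smooth function $k(\tau)$, equal to $C_1+2$ for $\tau\le T$, with $-a\le k''\le0$ everywhere and $k''=-a$ for large $\tau$. Then $h+k$ is convex. Fix $T'$ such that $k<-C_1-(\tau-T)$ for $\tau\ge T'$.

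For large $s$, choose a smooth function $0\le g\le2$ which equals $2$ on $E=\{u\le-s,\ \tau\le T'\}$ and is supported in $\{u\le1-s,\ \tau\le T'+1\}$. By \eqref{small}, Lemma~\ref{int} and the Cauchy-Schwarz inequality, $g\nu/\theta^n$ is as small as we like in $L^p$ once $s$ is large, uniformly in $b$. Fix such an $s$. Yau's theorem and Lemma~\ref{kol} give a smooth function $v$ on $Z_b$ and a constant $0<c\le1$ with
$$
(\theta+\ddb v)^n=g\nu+c\,\theta^n,\qquad|v|\le C_1 .
$$

For $0<\eta<1$, define
$$
V=v+k\ \text{ on }\{\tau\le T\},\qquad V=\max\big(v+k,\ \chi-\eta(\tau-T)\big)\ \text{ on }\{\tau\ge T\}.
$$
The first entry of the maximum is the larger one at $\tau=T$, and the second is the larger one for $\tau\ge T'$. The function $u-V$ tends to $+\infty$ at infinity, so it has a minimum at some point $x$.

If $V(x)$ were given by the second entry, we would have $\omega\ge\omega_0+\ddb\chi$ at $x$, contradicting \eqref{bar}. So $\tau(x)\le T'$, and at $x$,
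$$
\omega\ge\omega_0+\ddb(v+k)\ge\theta+\ddb v .
$$
Taking top powers gives $g(x)<1$. Hence $x\notin E$, that is, $u(x)>-s$. Since $V\le2C_1+2$, we get $u\ge V-s-2C_1-2$ everywhere. Letting $\eta\to0$ proves that $|u|\le C$.

\emph{Step 4: derivatives and decay.} The bisectional curvature of $\omega_0$ is uniformly bounded above. Indeed, on $\{\tau\le T_0\}$ this metric is induced from $(\bbP^N,\theta)$, and elsewhere it has uniformly bounded geometry. The Chern-Lu inequality gives
$$
\Delta_\omega\big(\log\tr_\omega\omega_0-Cu\big)\ge\tr_\omega\omega_0-C'.
$$
As $\tr_\omega\omega_0\to n$ at infinity, the maximum principle yields $\omega\ge c\,\omega_0$. Together with $\omega^n=\nu$, this makes the two metrics uniformly equivalent on $\{\tau\ge T_0\}$ and on compact sets away from the singularities. The Evans-Krylov and Schauder estimates bound all derivatives of $u$ there.

On the end, the equation $\omega^n-\omega_0^n=\nu-\omega_0^n$ is a uniformly elliptic linear equation for $u$. Its right side is $O(e^{-\tau/2})$, and its operator annihilates $\tau$. Let $o(R)$ be the oscillation of $u$ on $\{\tau\ge R\}$. With a multiple of $\chi$ as a barrier, the maximum principle shows that $o(R)$ exceeds the oscillation on $\{\tau=R\}$ by at most $Ce^{-R/4}$. Harnack's inequality on a band then gives
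$$
o(R+1)\le\lambda\,o(R)+Ce^{-R/4}
$$
for a uniform $\lambda<1$. So $u$ approaches a constant at a uniform exponential rate. By Schauder estimates its derivatives decay at the same rate.

\emph{Step 5: the diameter.} Let $x\in\{\tau\le T\}$, and let $r$ be its distance to $\{\tau=T+1\}$, attained at $x'$. The ball $B(x,r)$ lies in $\{\tau\le T+1\}$, whose volume is bounded by Corollary~\ref{cont}. If $r\ge2$, the Bishop-Gromov inequality therefore bounds the volume of $B(x,r+1)\setminus B(x,r-1)$ by $C/r$. This annulus contains $B(x',1)$, whose volume is bounded below by Step 4. So $r\le C$. The hypersurface $\{\tau=T+1\}$ has bounded diameter, and the diameter bound follows.

\emph{Step 6: convergence.} Lift a convergent sequence in $\bM$ to a convergent sequence $b_j\to b$ in a slice. By Step 4, a subsequence of the potentials converges smoothly on compact subsets of the regular locus of $Z_b\setminus S$. The limit is a bounded solution of the same equation, and it approaches a constant exponentially.

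Suppose that $u$ and $u'$ are two such limits, with metrics $\omega$ and $\omega'$. Integration by parts is valid for bounded potentials on a resolution, and gives
$$
\int i\pa(u-u')\wedge\db(u-u')\wedge\sum_{j=0}^{n-1}\omega^j\wedge(\omega')^{n-1-j}=0 .
$$
So $u-u'$ is constant, and the whole sequence of metrics converges.
\end{proof}

\end{document}
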